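\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{MainTheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\ab}{\mathsf{ab}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Al}{\mathsf{A}}
\newcommand{\Sy}{\mathsf{S}}

\begin{document}

\title[Representation growth and subgroup growth]
{Representation growth, finite generation,\\
and subgroup growth of profinite groups}
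\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A theorem of Mann states that a profinite group of polynomial subgroup
growth is finitely generated. Klopsch, Piccolo, and Sp\"ath recently
proved the analogue for polynomial representation growth in the
quasi-semisimple case. We prove it for all profinite groups. We also
show that a profinite group has quasi-polynomial representation growth
if and only if its subgroup growth and its abelianization growth are
both quasi-polynomial. The main step is a bound of optimal order: every
finite subgroup of $\PGL_n(\CC)$ has an orbit of length
$n^{O(\log n)}$ on projective space.
\end{abstract}

\maketitle

\section{Introduction}

A well-known theorem of Mann \cite{Mann} says that a profinite group
with only polynomially many open subgroups of each index is
topologically finitely generated, see also \cite[Theorem~10.6]{LS}.
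This paper is concerned with the corresponding problem for irreducible
representations and, more generally, with the problem of how the
representation growth of a group is related to its subgroup growth.

For a profinite group $G$, let $\Irr(G)$ be the set of its continuous
irreducible complex characters, and set
\begin{align*}
R_n(G)&:=|\{\chi\in\Irr(G)\mid \chi(1)\leq n\}|,\\
s_n(G)&:=|\{H\leq G\mid H\text{ is open and }[G:H]\leq n\}|,\\
\ab_n(G)&:=\sup\{[H:H']\mid H\text{ is open and }[G:H]\leq n\}.
\end{align*}
Here $H'$ is the closed derived subgroup, and the value $\infty$ is
allowed. Following Lubotzky and Martin \cite{LM}, we say that $G$ has
\emph{polynomial representation growth} (PRG) if $R_n(G)$ is bounded by
a polynomial in $n$. All logarithms are to base $2$.

A pro-$p$ group with PRG is finitely generated, because its Frattini
quotient is abelian. Klopsch, Piccolo, and Sp\"ath
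\cite[Proposition~3.8]{KPS} proved finite generation for
quasi-semisimple profinite groups with PRG, and pointed out the analogy
with subgroup growth. To our knowledge, the general case has remained
open. Our first result settles it, and shows that one may even choose
the generators at random with respect to the Haar measure.

\begin{MainTheorem}\label{main-generation}
Every profinite group with polynomial representation growth is finitely
generated. More precisely, there is an absolute constant $b$ with the
following property. If $R_n(G)\leq Kn^c$ for all $n\geq 1$, and
$k\geq c+\log K+b+2$, then $k$ independent random elements generate $G$
with probability greater than $1/3$.
\end{MainTheorem}

The growth hypothesis in Theorem~\ref{main-generation} cannot be
weakened. For every positive function $f$ tending to infinity, there is
a profinite group $G$ with $R_n(G)\leq n^{f(n)}$ that is not finitely
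generated (Proposition~\ref{prop-threshold}). Elementary abelian
$2$-groups show that the coefficient of $\log K$ is optimal as well.

For pro-$p$ groups, Larsen and Lubotzky \cite[\S10]{LL} compared the two
kinds of growth, using the fact that such groups are monomial. In
particular, they showed that a pro-$p$ group with PRG has subgroup
growth at most $n^{O(\log n)}$. For general groups, Sabatini
\cite{Sabatini} and Jezernik \cite{Jezernik} have studied the relation
between $R_n(G)$ and $\ab_n(G)$. Our second result compares all three
functions, in both directions and with no hypothesis on the group. A
function is called \emph{quasi-polynomial} if, for some constant $e$, it
is at most $2^{(\log n)^e}$ for all large $n$.

\begin{MainTheorem}\label{main-growth}
There are absolute constants $b$ and $C$ such that the following hold
for every profinite group $G$ and every $n\geq 2$.
\begin{enumerate}[\rm(i)]
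\item $\ab_n(G)\leq nR_n(G)$ and
$s_n(G)\leq n^{b+3}\,(nR_n(G))^{\log n}$.
\item $R_n(G)\leq N\,s_N(G)\,\ab_N(G)$, where
$N:=\lfloor n^{C\log n}\rfloor$.
\end{enumerate}
In particular, $R_n(G)$ is quasi-polynomial if and only if both
$s_n(G)$ and $\ab_n(G)$ are quasi-polynomial. Moreover, if
$R_n(G)=O(n^c)$, then
\[
\limsup_{n\to\infty}\frac{\log s_n(G)}{(\log n)^2}\leq\frac{c+1}{2}.
\]
\end{MainTheorem}

By passing to the profinite completion, we see that every abstract group
with PRG has subgroup growth at most $n^{O(\log n)}$. This growth type
is attained: for a prime $p\geq5$, the group $\SL_3(\FF_p[[t]])$ has PRG
and subgroup growth of type $n^{\log n}$, see \cite[\S10]{LL}. The same
example shows that ``quasi-polynomial'' cannot be replaced by
``polynomial'' in Theorem~\ref{main-growth}. We do not obtain a
characterization of PRG itself.

To prove Theorem~\ref{main-growth}(ii) we need a substitute for
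monomiality that is valid in every finite group. The sharp form of
Jordan's theorem, due to Collins \cite{Collins}, implies that a
representation of degree $n\geq71$ has an eigenvector for some subgroup
of index at most $(n+1)!$. A much smaller index suffices.

\begin{MainTheorem}\label{main-orbit}
There is an absolute constant $C$ such that every finite subgroup of
$\PGL_n(\CC)$ has an orbit of length at most $n^{C\log n}$ on the lines
of $\CC^n$. Hence every irreducible character of degree $n$ of a finite
group has a linear constituent on some subgroup of index at most
$n^{C\log n}$.
\end{MainTheorem}

The Weil representations of symplectic groups show that this is best
possible up to the value of $C$ (Proposition~\ref{prop-weil}).

The classification of finite simple groups enters twice: through a known
bound on the number of core-free maximal subgroups
(Theorem~\ref{thm-corefree}), and in the almost simple case of
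Theorem~\ref{main-orbit} (Theorem~\ref{thm-simple}).


\section{Preliminaries}

A continuous finite-dimensional complex representation of a profinite
group has finite image, so we may freely use the character theory of
finite groups \cite{Isaacs}. We allow any real number $n\geq1$ as the
subscript in $R_n(G)$. The first lemma is standard, compare \cite{LM}.

\begin{lemma}\label{lem-restriction}
Let $H$ be an open subgroup of index $h$ in a profinite group $G$. Then
$R_j(H)\leq hR_{jh}(G)$ for every $j\geq1$.
\end{lemma}

\begin{proof}
Each $\theta\in\Irr(H)$ of degree at most $j$ lies under an irreducible
constituent $\chi$ of $\theta^G$, and $\chi(1)\leq jh$. On the other
hand, $[\chi_H,\chi_H]\leq h[\chi,\chi]=h$. So at most $h$ distinct
irreducible characters of $H$ lie under a given $\chi$.
\end{proof}

The next lemma lets irreducible characters detect maximal subgroups.

\begin{lemma}\label{lem-core}
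Let $M$ be a maximal open subgroup of a profinite group $G$. Then the
core of $M$ in $G$ is the kernel of an irreducible character of degree
less than $[G:M]$.
\end{lemma}

\begin{proof}
Let $\chi$ be a non-principal irreducible constituent of $(1_M)^G$. Then
$\chi(1)<[G:M]$, and $\Ker(\chi)$ contains the core of $M$. A module
affording $\chi$ has a nonzero $M$-fixed vector. If
$\Ker(\chi)\nleq M$, then $G=M\Ker(\chi)$ fixes this vector, a
contradiction. Thus $\Ker(\chi)$ lies in $M$, and hence in its core.
\end{proof}

The following result is due to Pyber, see
\cite[Theorem~1.3]{Lubotzky}. It is proved in the stronger form
$O(n^{3/2})$ by Liebeck, Pyber, and Shalev \cite{LPS}.

\begin{theorem}\label{thm-corefree}
There is an absolute constant $b>0$ such that, for every $n\geq2$, every
finite group has at most $n^b$ core-free maximal subgroups of index $n$.
\end{theorem}

This constant $b$ is fixed from now on. Let $m_n(G)$ denote the number
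of maximal open subgroups of index $n$ in $G$.

\begin{proposition}\label{prop-maximal}
For every profinite group $G$ and every $n\geq2$, we have
$m_n(G)\leq n^bR_n(G)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-core}, the maximal open subgroups of index $n$ have at
most $R_n(G)$ different cores. Those with a given core $L$ correspond to
the core-free maximal subgroups of index $n$ in the finite group $G/L$.
Now apply Theorem~\ref{thm-corefree}.
\end{proof}

For a finite subgroup $G$ of $\GL(V)$ or $\PGL(V)$, where $V$ is a
nonzero finite-dimensional complex vector space, we write $\mu(G,V)$ for
the least length of a $G$-orbit on the lines of $V$.

\begin{lemma}\label{lem-tensor}
Let $V=V_1\otimes\cdots\otimes V_k$, and let $G\leq\GL(V)$ be a finite
group that normalizes each of the subalgebras $\End(V_i)$ of $\End(V)$.
Then there are finite groups $G_i\leq\PGL(V_i)$ such that
$\mu(G,V)\leq\prod_{i=1}^k\mu(G_i,V_i)$.
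\end{lemma}

\begin{proof}
By the Skolem--Noether theorem, each $g\in G$ acts on $\End(V_i)$ as
conjugation by some $g_i\in\GL(V_i)$, which is unique up to a scalar.
This defines a homomorphism from $G$ to $\PGL(V_i)$. Let $G_i$ be its
image. The element $g^{-1}(g_1\otimes\cdots\otimes g_k)$ centralizes
$\End(V)$ and so is a scalar. Therefore
\[
g(\ell_1\otimes\cdots\otimes\ell_k)
=g_1\ell_1\otimes\cdots\otimes g_k\ell_k
\]
for all lines $\ell_i\subseteq V_i$. It remains to choose each $\ell_i$
in a shortest $G_i$-orbit.
\end{proof}


\section{Finite generation}

We can now prove Theorem~\ref{main-generation}. The passage from maximal
subgroups to random generation is the usual one, see \cite{Mann}.

\begin{theorem}\label{thm-generation}
Let $G$ be a profinite group with $R_n(G)\leq Kn^c$ for all $n\geq1$,
and let $k\geq c+\log K+b+2$ be an integer. Then $k$ independent random
elements generate $G$ with probability greater than $1/3$.
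\end{theorem}

\begin{proof}
Every proper closed subgroup of $G$ lies in a maximal open subgroup. So
the $k$-tuples that do not generate $G$ form the union of the sets
$M^k$, where $M$ runs over the maximal open subgroups. By
Proposition~\ref{prop-maximal}, this union is countable and has measure
at most
\[
\sum_{n\geq2}\frac{m_n(G)}{n^k}
\leq\sum_{n\geq2}Kn^{c+b-k}
\leq\sum_{n\geq2}\frac{K}{n^{\log K}}\cdot\frac1{n^2}.
\]
Since $K\geq R_1(G)\geq1$, we have $n^{\log K}\geq K$ for $n\geq2$. The
last sum is therefore at most $\pi^2/6-1<2/3$.
\end{proof}

Next we show that no superpolynomial growth bound has the same effect.

\begin{proposition}\label{prop-threshold}
Let $f$ be a positive function on the positive integers with
$f(n)\to\infty$. Then there is a profinite group $G$ that is not
finitely generated and satisfies $R_n(G)\leq n^{f(n)}$ for all $n$.
\end{proposition}

\begin{proof}
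Choose primes $7\leq p_1<p_2<\cdots$ such that $f(n)\geq4j+11$ whenever
$n\geq\sqrt{p_j}$. Set
\[
G_i:=(\FF_{p_i}^2)^i\rtimes\SL_2(p_i),\qquad G:=\prod_{i\geq1}G_i,
\]
where $\SL_2(p_i)$ acts naturally on each copy of $\FF_{p_i}^2$.

Taking linear combinations of the $i$ copies gives $p_i^i$ distinct
homomorphisms from $G_i$ to $\FF_{p_i}^2\rtimes\SL_2(p_i)$, a group of
order less than $p_i^5$. Hence $G_i$ needs at least $i/5$ generators,
and $G$ is not finitely generated.

The normal closure of $\SL_2(p_i)$ in $G_i$ is $G_i$. So a nontrivial
irreducible representation of $G_i$ is nontrivial on $\SL_2(p_i)$, and
has degree at least $(p_i-1)/2\geq\sqrt{p_i}$. As
$|\Irr(G_i)|\leq|G_i|\leq p_i^{2i+3}$, we obtain
\begin{equation}\label{eq-zeta}
\sum_{\chi\in\Irr(G_1\times\cdots\times G_j)}\chi(1)^{-(4j+10)}
\leq\prod_{i=1}^j(1+p_i^{-2})<2.
\end{equation}
If $n<\sqrt{p_1}$, then $R_n(G)=1$. If
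$\sqrt{p_j}\leq n<\sqrt{p_{j+1}}$, then every irreducible character of
$G$ of degree at most $n$ factors through $G_1\times\cdots\times G_j$.
By \eqref{eq-zeta}, it follows that
$R_n(G)\leq2n^{4j+10}\leq n^{f(n)}$.
\end{proof}


\section{Short orbits on lines}

The almost simple case of Theorem~\ref{main-orbit} is the following
statement. We postpone its proof to Section~\ref{sec-simple}.

\begin{theorem}\label{thm-simple}
There is an absolute constant $C_0$ with the following property. Let
$\dim V=n$, and let $X\leq\PGL(V)$ be a finite almost simple group whose
socle is irreducible on $V$. Then $\log\mu(X,V)\leq C_0(\log n)^2$.
\end{theorem}

We deduce Theorem~\ref{main-orbit}, restated below, by the
Clifford-theoretic case division familiar from Aschbacher's theorem
\cite{Aschbacher}.

\begin{theorem}\label{thm-orbit}
Set $C:=\max\{C_0,6\}$. If $\dim V=n\geq1$ and $X\leq\PGL(V)$ is finite,
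then $\log\mu(X,V)\leq C(\log n)^2$.
\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Let $G$ be the
full preimage of $X$ in $\SL(V)$, and let $Z$ be the group of scalars in
$\SL(V)$. Then $G$ is finite, $Z$ is cyclic, and $X=G/Z$. If $V$ is
reducible, we apply the induction hypothesis to a proper nonzero
submodule. So we assume that $V$ is irreducible.

\smallskip
(i) Suppose that $G$ permutes transitively the summands of a
decomposition $V=V_1\oplus\cdots\oplus V_k$ with $k\geq2$. The
stabilizer of $V_1$ has index $k$. Applying the induction hypothesis to
its image in $\PGL(V_1)$, and using $\log k\geq1$, we get
\[
\log\mu(G,V)\leq\log k+C(\log n-\log k)^2\leq C(\log n)^2.
\]
Thus we may assume that $V$ is primitive. By Clifford's theorem, every
normal subgroup of $G$ is then homogeneous on $V$.

\smallskip
(ii) Suppose that some non-scalar normal subgroup $N$ of $G$ is
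reducible. Then $V=V_1\otimes V_2$, where $N$ spans $\End(V_1)$, and
both dimensions $n_i:=\dim V_i$ are at least $2$. The group $G$
normalizes $\End(V_1)$ and its centralizer $\End(V_2)$. By
Lemma~\ref{lem-tensor} and induction,
\[
\log\mu(G,V)\leq C(\log n_1)^2+C(\log n_2)^2\leq C(\log n)^2.
\]
So we may assume that every non-scalar normal subgroup of $G$ is
irreducible.

Let $N/Z$ be a minimal normal subgroup of $X$. Then $\bC_G(N)=Z$ by
Schur's lemma. If $gZ$ centralizes $N/Z$, then $xZ\mapsto[g,x]$ is a
homomorphism from $N/Z$ to $Z$, and it is trivial only when $g\in Z$.
This gives an embedding
\begin{equation}\label{eq-centralizer}
\bC_X(N/Z)\hookrightarrow\Hom(N/Z,Z).
\end{equation}

\smallskip
(iii) Suppose that $N/Z$ is abelian. Then $|N/Z|=n^2$ by
\cite[Theorem~2.31]{Isaacs}, so $N/Z$ is generated by at most $2\log n$
elements. By \eqref{eq-centralizer},
\[
|X|\leq n^2\,|\Aut(N/Z)|\leq n^{2+4\log n}.
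\]
Hence $\log\mu(X,V)\leq\log|X|\leq6(\log n)^2$.

\smallskip
(iv) Finally, suppose that $N/Z=N_1/Z\times\cdots\times N_k/Z$ with
non-abelian simple factors. Then $\bC_X(N/Z)=1$ by
\eqref{eq-centralizer}. If $k=1$, then $X$ is almost simple with
irreducible socle, and Theorem~\ref{thm-simple} applies.

Let $k\geq2$. For $i\neq j$ and $g\in N_i$, the map $xZ\mapsto[g,x]$ is
a homomorphism from the perfect group $N_j/Z$ to $Z$. So
$[N_i,N_j]=1$. As $N$ is irreducible, it follows that
$V=V_1\otimes\cdots\otimes V_k$, where $N_i$ spans $\End(V_i)$. The
group $G$ permutes the $N_i$ transitively, so the $V_i$ have a common
dimension $m\geq2$, and $n=m^k$. The kernel of this permutation action
has index at most $k!$ and satisfies the hypothesis of
Lemma~\ref{lem-tensor}. Since $\log k!\leq k(k-1)$ and
$C(\log m)^2\geq1$, induction yields
\[
\log\mu(G,V)\leq k(k-1)+kC(\log m)^2\leq Ck^2(\log m)^2=C(\log n)^2.
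\qedhere
\]
\end{proof}

The order of magnitude in Theorem~\ref{thm-orbit} is correct.

\begin{proposition}\label{prop-weil}
Let $a\geq20$, $n:=3^a$, and $t:=\lfloor a/10\rfloor$. Then
$\PGL_n(\CC)$ has a finite subgroup all of whose orbits on lines have
length at least $3^{\binom t2-1}$.
\end{proposition}

\begin{proof}
Let $V$ be the space of complex functions on $\FF_3^a$, and let
$X\leq\PGL(V)$ be the image of the Weil representation of
$\Sp_{2a}(3)$, see \cite{Gerardin}. The group $X$ contains the class of
the Fourier transform. It also contains the class of multiplication by
$e^{2\pi iQ/3}$, for each quadratic form $Q$ on $\FF_3^a$. These
multiplications form a subgroup $U$.

By the uncertainty principle for finite abelian groups, the supports of
a nonzero function and of its Fourier transform have sizes whose product
is at least $3^a$. Hence each $X$-orbit contains a line $\CC v$ for
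which the support $Y$ of $v$ satisfies $|Y|\geq3^{a/2}$. The element of
$U$ defined by $Q$ fixes $\CC v$ if and only if $Q$ is constant on $Y$.
So the $U$-orbit of $\CC v$ has length at least $3^{D-1}$, where $D$ is
the dimension of the space of restrictions of quadratic forms to $Y$.

To bound $D$, we use the standard-monomial form of the Sauer--Shelah
argument. Fix a monomial order on $\FF_3[x_1,\ldots,x_a]$. Let
$\mathcal B$ be the set of monomials that are not leading monomials of
polynomials vanishing on $Y$. Then $\mathcal B$ is closed under taking
divisors, and it restricts to a basis of the space of functions
$Y\to\FF_3$. All its exponents are at most $2$, since $x_i^3-x_i$
vanishes on $Y$.

If each member of $\mathcal B$ involved fewer than $t$ variables, then
the entropy bound for binomial sums would give
\[
|Y|=|\mathcal B|\leq2^{a/10}\sum_{i\leq a/10}\binom ai
\leq2^{0.1a+0.47a}<3^{a/2},
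\]
a contradiction. So some member of $\mathcal B$ involves at least $t$
variables. Its square-free quadratic divisors lie in $\mathcal B$, and
therefore $D\geq\binom t2$.
\end{proof}


\section{Subgroup growth}

We count open subgroups by means of chains of maximal subgroups, a
standard device in subgroup growth \cite{LS}.

\begin{lemma}\label{lem-chains}
For every profinite group $G$ and every $n\geq2$,
\[
s_n(G)\leq n^{b+3}\prod_{u=0}^{\lfloor\log n\rfloor-1}
\frac n{2^u}\,R_{n/2^u}(G).
\]
\end{lemma}

\begin{proof}
Denote the product by $P$, and note that each of its factors is at
least $1$. Let $2\leq h\leq n$. Every open subgroup of index $h$ is the
last term of a chain
\[
G=H_0>H_1>\cdots>H_t
\]
in which $H_i$ is maximal in $H_{i-1}$. Put $j_i:=[H_{i-1}:H_i]$ and
$h_i:=[G:H_i]$. Then $t\leq\lfloor\log n\rfloor$ and
$h_i\leq n/2^{t-i}$.

Fix the sequence $(j_1,\ldots,j_t)$. By Proposition~\ref{prop-maximal}
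and Lemma~\ref{lem-restriction}, once $H_{i-1}$ has been chosen, the
number of choices for $H_i$ is at most
\[
j_i^{\,b}R_{j_i}(H_{i-1})\leq j_i^{\,b}\,h_{i-1}R_{h_i}(G)
\leq j_i^{\,b}\,\frac n{2^{t-i}}\,R_{n/2^{t-i}}(G).
\]
Hence at most $n^bP$ chains have this sequence of indices.

Let $F(h)$ be the number of ordered factorizations of $h$ into factors
greater than $1$. We have $F(1)=1$, and
$F(h)=\sum_{1<j\mid h}F(h/j)$ for $h>1$. Since
$\sum_{j\geq2}j^{-2}<1$, induction gives $F(h)\leq h^2$. So $G$ has at
most $n^{b+2}P$ open subgroups of index $h$. This also holds for $h=1$,
and summing over $h\leq n$ proves the lemma.
\end{proof}

We now have everything needed for Theorem~\ref{main-growth}.

\begin{proof}[Proof of Theorem~\ref{main-growth}]
(i) If $H$ is open of index at most $n$, then
$[H:H']=R_1(H)\leq nR_n(G)$ by Lemma~\ref{lem-restriction}. The bound on
$s_n(G)$ follows from Lemma~\ref{lem-chains}, since each factor of the
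product is at most $nR_n(G)$.

\smallskip
(ii) Let $\chi\in\Irr(G)$ have degree at most $n$. By
Theorem~\ref{thm-orbit}, a module affording $\chi$ contains a line whose
stabilizer $H$ is open of index at most $N$. Let $\lambda$ be the linear
character of $H$ afforded by this line. By Frobenius reciprocity, $\chi$
is a constituent of $\lambda^G$. There are at most $s_N(G)\,\ab_N(G)$
such pairs $(H,\lambda)$, and each $\lambda^G$ has at most $N$
irreducible constituents. This proves (ii).

\smallskip
Non-decreasing quasi-polynomial functions remain quasi-polynomial under
taking products, raising to the power $\log n$, and substituting
$\lfloor n^{C\log n}\rfloor$ for $n$. So (i) and (ii) give the two
directions of the stated equivalence.

Finally, suppose that $R_n(G)\leq Kn^c$ for all $n\geq1$, and put
$L:=\log n$. Since
$\sum_{u=0}^{\lfloor L\rfloor-1}(L-u)\leq L(L+1)/2$,
Lemma~\ref{lem-chains} gives
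\[
\log s_n(G)\leq\frac{c+1}2\,L(L+1)+(b+3+\log K)L,
\]
which implies the last assertion.
\end{proof}


\section{Proof of Theorem~\ref{thm-simple}}\label{sec-simple}

Let $S$ be the socle of $X$, so that $X\leq\Aut(S)$. We have $n\geq2$
and $\mu(X,V)\leq|\Aut(S)|$. By enlarging $C_0$, we may therefore
disregard finitely many groups $S$. By the classification, it remains to
treat the groups of Lie type and the alternating groups $\Al_m$ with
$m\geq9$.

\subsection{Groups of Lie type}
Let $S$ be defined over $\FF_q$, and let $r$ be the rank of the
corresponding algebraic group. The bounds of Landazuri and Seitz
\cite{Landazuri-Seitz} provide an absolute constant $\delta>0$ such that
every nontrivial complex projective representation of $S$ has degree at
least $q^{\delta r}$. The order formulas provide an absolute constant
$\gamma$ with $|\Aut(S)|\leq q^{\gamma r^2}$. As $\log q\geq1$, we
obtain
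\[
\log\mu(X,V)\leq\gamma(r\log q)^2\leq\gamma\delta^{-2}(\log n)^2.
\]

\subsection{Alternating groups}
For a partition $\lambda$ of $m$, let $\lambda'$ be the conjugate
partition, let $\chi^\lambda\in\Irr(\Sy_m)$ be the corresponding
character, and put
\[
\kappa(\lambda):=m-\max\{\lambda_1,\lambda_1'\}.
\]
We need only the following crude consequence of the branching rule.

\begin{lemma}\label{lem-partition}
For every partition $\lambda$, we have
$\chi^\lambda(1)\geq2^{\kappa(\lambda)/2}$.
\end{lemma}

\begin{proof}
We use induction on $m$. The claim is trivial if $\lambda$ is a row or a
column. Otherwise $m\geq3$, and there are at least two ways to remove
two boxes from $\lambda$ in succession. Indeed, either $\lambda$ has two
removable boxes, or it is a rectangle with both sides at least $2$, in
which case removing its corner leaves two removable boxes. Each
resulting partition $\nu$ satisfies
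$\kappa(\nu)\geq\kappa(\lambda)-2$. The branching rule now gives
$\chi^\lambda(1)\geq2\cdot2^{(\kappa(\lambda)-2)/2}$.
\end{proof}

Let $S=\Al_m$ with $m\geq9$. Then $\Aut(S)=\Sy_m$, and the Schur
multiplier of $S$ has order $2$.

Suppose first that the action of $S$ on $V$ does not lift to a linear
representation of $S$. Then it lifts to a faithful irreducible
representation of $2.\Al_m$. By Schur's results, see
\cite{Hoffman-Humphreys}, we have $n\geq2^{\lfloor(m-2)/2\rfloor}$.
Hence $m\leq2\log n+3\leq5\log n$, and
\[
\log\mu(X,V)\leq\log m!\leq m^2\leq25(\log n)^2.
\]

In the remaining case, $V$ affords a non-principal character
$\theta\in\Irr(\Al_m)$. The least degree of such a character is $m-1$,
so $m\leq n+1\leq n^2$. Choose $\lambda$ such that $\chi^\lambda$ lies
over $\theta$. Since $\chi^\lambda$ and $\chi^{\lambda'}$ agree on
$\Al_m$, we may assume that $\lambda_1\geq\lambda_1'$. In particular,
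$\lambda_1\geq3$. Put $k:=\kappa(\lambda)=m-\lambda_1$. As
$\chi^\lambda(1)\leq2n$, Lemma~\ref{lem-partition} shows that
\[
k\leq2\log(2n)\leq4\log n.
\]

By the branching rule, the restriction of $\chi^\lambda$ to $\Sy_{m-k}$
contains the principal character. The irreducible constituents of the
restriction of $\chi^\lambda$ to $\Al_m$ are $\Sy_m$-conjugate.
Therefore some $\Sy_m$-conjugate of $\Al_{m-k}$ fixes a nonzero vector
of $V$. This subgroup has index at most $2m^k$ in $X$, and so
\[
\log\mu(X,V)\leq1+k\log m\leq9(\log n)^2.
\]
This finishes the proof of Theorem~\ref{thm-simple}.

\subsection{Final remarks}
Neither condition can be omitted from the characterization in
Theorem~\ref{main-growth}. The group $\ZZ_p$ has logarithmic subgroup
growth and infinitely many linear characters. The group
$G=\prod_{m\geq5}\Al_m^{2^m}$ has no abelian composition factors, so
$\ab_n(G)$ is polynomially bounded by the main result of
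\cite{Sabatini}. However, $R_m(G)\geq2^m$ for $m\geq5$.

Polynomial representation growth also controls representations over
finite fields. Let $W$ be a continuous irreducible $\FF_pG$-module of
dimension at most $d$, and let $H$ be the stabilizer of a nonzero
vector. Then $[G:H]\leq p^d$, and $W$ is a quotient of the permutation
module $\FF_p[G/H]$. So an irreducible Brauer constituent of $W$ occurs
in the reduction of some $\chi\in\Irr(G)$ of degree at most $p^d$.
Non-isomorphic irreducible $\FF_pG$-modules share no Brauer constituent,
and hence there are at most $p^dR_{p^d}(G)$ choices for $W$. If $G$ has
PRG, this is at most $p^{ed}$, with $e$ independent of $p$ and $d$. Thus
every profinite group with PRG has uniformly bounded exponential
representation growth in the sense of Kionke and Vannacci
\cite[Definition~5.1]{KV}.


\end{document}
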